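# Bi-solitons of the exact deep-water equations: a proof of persistence and a binding criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that long-lived bi-solitons exist in the fully nonlinear equations for gravity waves on deep water, and we determine which pairs of solitons form them. For small steepness $\varepsilon$, the nonlinear Schrödinger equation (NLSE) is known to describe wave packets for times of order $\varepsilon^{-2}$. We show that NLSE multi-solitons with distinct eigenvalues persist in the exact equations up to time $\varepsilon^{-3+\kappa}$, for any $\kappa>0$. We also justify the inverse scattering transform (IST) perturbation theory for two overlapping solitons up to time $\varepsilon^{-11/4+\kappa}$. Their separation obeys Newton's equation with an explicit potential created by the wave-induced mean flow. This gives a criterion for binding or escape that leaves out only separatrix data. Bound pairs exist for every ratio of unequal amplitudes, and for a small ratio we find the potential well in closed form.

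---

Two solitons of an integrable equation can travel together and form a breathing complex, but the complex has no binding energy. Any difference of velocities, however small, pulls it apart [1]. Whether such a complex survives in a physical system is therefore decided by the terms that break integrability. IST perturbation theory describes their effect on the soliton eigenvalues [2]. For the NLSE with a quintic correction, Besley, Miller and Akhmediev formally reduced this description to Newton's equations by averaging over the relative phase [3].

We study the question for two-dimensional potential flow of infinite depth, with $g=1$. The elevation $\eta$ and the surface potential $\psi$ satisfy [4]

$$
\eta_t=G(\eta)\psi,\qquad 
\psi_t=-\eta-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},\tag{1}
$$

where $G$ is the Dirichlet–Neumann operator. Put $D=-i\partial_x$, $\Lambda=|D|^{1/2}$ and $u=\eta+i\Lambda\psi$. A packet with unit carrier wave number and envelope $q$ is

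$$
\mathcal Pq=\frac{\varepsilon}{\sqrt2}\,\bar q(X)\,e^{i(x-t)},\qquad X=\varepsilon\Big(x-\frac t2\Big),\qquad \tau=\frac{\varepsilon^2t}{4}.
$$

To leading order, $u=\mathcal Pq$ solves (1) if

$$
iq_\tau+\tfrac12q_{XX}+|q|^2q=0.\tag{2}
$$

Bi-solitons of (1) were found in simulations by Kachulin, Dremov and Dyachenko [5]. Gelash, Dremov, Mullyadzhanov and Kachulin [6] followed their eigenvalues numerically over hundreds of oscillations and compared them with IST perturbation theory. They asked which initial eigenvalues produce a long-lived pair. On the rigorous side, Totz and Wu [7] and Ifrim and Tataru [8] justified (2) for a fixed range of $\tau$, that is, for a bounded number of oscillations. Binding acts only when $\tau\sim\varepsilon^{-1/2}$, so it lies outside that range. We know of no earlier proof that reaches this scale for (1).

We use the Zakharov–Shabat system

$$
\Phi_X=\begin{pmatrix}-i\lambda&q\\-\bar q&i\lambda\end{pmatrix}\Phi,\qquad \operatorname{Im}\lambda>0.
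$$

Its Jost solutions are $\Phi^-\sim(e^{-i\lambda X},0)$ at $-\infty$ and $\Phi^+\sim(0,e^{i\lambda X})$ at $+\infty$. At an eigenvalue $\lambda_j$ one has $\Phi^-=b_j\Phi^+$. The amplitude, velocity, position and phase of the $j$th soliton are defined by

$$
\lambda_j=\tfrac12(-v_j+ia_j),\qquad b_j=e^{a_jx_j-i\theta_j}.
$$

Let $\mathcal H=-i\operatorname{sgn}D$ be the Hilbert transform, and set

$$
\mathcal M(u)=\tfrac12|D|(\mathcal H\eta)^2+i\Lambda\mathcal H(\mathcal H\eta\,|D|\psi).
$$

We call $u(0)\in H^\infty$ *admissible* for an envelope $Q_0$ if

$$
\|u(0)-\mathcal PQ_0+\mathcal M(\mathcal PQ_0)\|_{H^{N+1}}\le\varepsilon^2 .
$$

Admissible data thus form a ball around the packet with its second-order Stokes correction. The envelope $q(\tau)$ of the resulting solution is defined in the Supplemental Material by removing the bound harmonics and projecting near the carrier.

**Theorem 1.** *Fix $0<\kappa<1/4$ and a compact family of $n$-solitons, each with distinct eigenvalues. There are $N$ and $\varepsilon_0$ such that the following holds for $\varepsilon<\varepsilon_0$. If $u(0)$ is admissible for a member $Q_0$ of the family, the solution of (1) is smooth for $0\le t\le\varepsilon^{-3+\kappa}$. Throughout this interval its envelope has simple eigenvalues $\lambda_j(\tau)$ within $\varepsilon^{\kappa/2}$ of those of $Q_0$. The $n$-soliton $Q(\tau)$ with the same $\lambda_j,b_j$ satisfies*

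$$
\|u-\mathcal PQ\|_{L^2}\le\varepsilon^{\kappa/3}\|\mathcal PQ\|_{L^2}.
$$

Theorem 1 does not say whether the solitons stay together. To decide this, take two solitons with $a_1>a_2$. Let $d=x_1-x_2$ and $\varphi=\theta_1-\theta_2+(v_1-v_2)x_1$. At zero velocities the intensity of the two-soliton solution is

$$
\rho=\partial_X^2\log(\cosh\Theta-\cos\varphi),\qquad
\cosh\Theta=\frac{a_1^2+a_2^2}{2a_1a_2}\cosh\xi_1\cosh\xi_2-\sinh\xi_1\sinh\xi_2,\tag{3}
$$

where $\xi_j=a_j(X-x_j)$. It oscillates with period $T=4\pi/(a_1^2-a_2^2)$ in $\tau$. Write $[f]^2=\int f\,|D|f\,dX$, and define

$$
V(d)=\frac1{4\pi}\int_0^{2\pi}[\rho]^2d\varphi-\frac{12\zeta(3)}{\pi^3}(a_1^4+a_2^4),\qquad \mu=\frac{2a_1a_2}{a_1+a_2}.\tag{4}
$$

Here and in Theorem 2, $V$, $\mu$ and $T$ are evaluated at the initial amplitudes.

**Theorem 2.** *Fix $\kappa$ as above, $a_1>a_2>0$, $U_1,U_2\in\mathbb R$ and $|d_0|<R$. Let $Q_0$ be the two-soliton with these amplitudes, velocities $v_j=\sqrt\varepsilon\,U_j$, separation $d_0$ and any phases. For $N$ large, $\varepsilon$ small and admissible data, the following hold for $t\le\varepsilon^{-11/4+\kappa}$, up to the first time at which $|d|=R$.*

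*(i) The quantity $h=\mu(v_1-v_2)^2/(2\varepsilon)+V(d)$ changes by at most $\varepsilon^\kappa$.*

*(ii) On bounded intervals of $s=\sqrt\varepsilon\,\tau$, the separation is within $O(\varepsilon^{1/2-\kappa})$ of the solution of*

$$
\mu\,d_{ss}=-V'(d),\qquad d(0)=d_0,\quad d_s(0)=U_1-U_2.\tag{5}
$$

*(iii) During one period $T$ the eigenvalues move by $O(\varepsilon)$. Their net displacements are $\varepsilon TV'(d)/(4a_1)$ and $-\varepsilon TV'(d)/(4a_2)$, with error $O(\varepsilon^{5/4})$.*

*(iv) $\|u-\mathcal PQ\|_{L^2}\le\varepsilon^{1/4}\|\mathcal PQ\|_{L^2}$.*

Put $h_0=\frac12\mu(U_1-U_2)^2+V(d_0)$. Parts (i) and (ii) give the following criterion.

* **Binding.** If $V(d_\pm)>h_0$ for some $d_-<d_0<d_+$, then $d_-<d<d_+$ for all $t\le\varepsilon^{-11/4+\kappa}$.
* **Escape.** If the orbit of (5) is unbounded, then $|d|$ reaches any prescribed $R$ within a time $O(\varepsilon^{-5/2})$.

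One of the two cases occurs unless $h_0$ is a critical value of $V$. This answers the question of [6] in the limit of small steepness. A bound pair survives about $\varepsilon^{-3/4+\kappa}$ breathing periods and $\varepsilon^{-1/4+\kappa}$ periods of the slow motion (5). Under the NLSE, the same data with $U_1\ne U_2$ would separate by about $\varepsilon^{-1/4+\kappa}$ soliton widths in this time.

The potential is even, and at large separation

$$
V(d)=-\frac{4a_1a_2}{\pi d^2}+O(|d|^{-3}).\tag{6}
$$

Hence $h_0<0$ always gives binding, and such data exist for every $a_1>a_2$. When $\gamma=a_2/a_1$ is small,

$$
V(d)=-\beta a_1^2a_2^2\operatorname{sech}^2(a_2d)+O(a_1^4\gamma^{5/2}),\qquad
\beta=\frac{96\zeta(3)}{\pi^3}-\frac{930\zeta(5)}{\pi^5}\approx0.57.\tag{7}
$$

Fully overlapping solitons then lie in a well. At $d_0=0$ and to leading order in $\gamma$, they are bound if $(v_1-v_2)^2<\beta\varepsilon a_1^2a_2$.

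The force comes entirely from Dysthe's mean-flow term [9]. The local corrections of the same order cancel over a period. The mean-flow term also produces the six-wave obstruction to integrability found by Sutherland and Yim [10]. Part (iii) accounts for eigenvalue trajectories of the kind seen in [6]: they are small loops, and they close to leading order at an equilibrium of $V$.

Our results are asymptotic. They give no numerical value of $\varepsilon_0$, and they do not assert that a bi-soliton lives forever. For intermediate amplitude ratios the shape of the well is given by the quadrature (4), which we have not evaluated.

---

# Supplemental Material

We fix $\delta\ll\kappa$ and then take $N$ large. The notation $A\lessapprox B$, or $A=O^*(B)$, means $|A|\lesssim\varepsilon^{-C\delta}B$ with an absolute constant $C$. It absorbs logarithms. Let $\omega(k)=|k|^{1/2}$. The *band* is $|k-1|\le1/100$, and $\Pi$ is the Fourier projection onto it.

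A multilinear term in $z,\bar z$ has input wave numbers $k_j$, signs $\iota_j$ (negative for $\bar z$) and output wave number $k=\sum\iota_jk_j$. Its phase is $\Xi=\omega(k)-\sum\iota_j\omega(k_j)$. A cubic term is *balanced* if it has type $zz\bar z$.

## A. Normal form

For large $l$, the function $G(\eta)\psi\in H^l$ is analytic in $(\eta,\psi_x)\in H^{l+2}\times H^l$ near zero. Its Taylor terms are $G_0=|D|$ and [11]

$$
G_n=\frac{|D|^{n-1}D\,\eta^nD}{n!}-\sum_{j<n}\frac{|D|^{n-j}\eta^{n-j}G_j}{(n-j)!}.
$$

**Lemma 1.** *There is a variable $z=u+\mathcal M(u)+(\text{higher terms})$ such that*

$$
iz_t=\Lambda z+\sum_{n=3}^{9}\mathcal N_n(z)+\text{remainder}.\tag{8}
$$

*The $\mathcal N_n$ are $n$-linear with polynomially bounded symbols. The remainder is $O(\|u\|_{H^{l+C}}^{10})$ in $H^l$. The inverse map has an expansion of the same kind. Moreover:*

*(a) The symbols of $\mathcal N_4$ carry the factor $|k|^{1/2}$.*

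*(b) A cubic interaction with at least three of its four wave numbers in the band is balanced.*

*(c) For inputs in the band, the symbol of $z_{k_1}z_{k_2}\bar z_{k_3}$ is*

$$
\mathcal T=\tfrac12-\tfrac14\big(|k_1-k_3|+|k_2-k_3|\big)+\ell+O(\max|k_j-1|^2),
$$

*where $\ell$ is a real linear form in the $k_j-1$.*

*Proof.* The first step is the known quadratic normal form [12]. Put $\alpha=\mathcal H\eta$, and write $u+\mathcal M(u)=\tilde\eta+i\Lambda\tilde\psi$. The quadratic terms of (1) are

$$
n_1=-(\eta\psi_x)_x-|D|(\eta|D|\psi),\qquad n_2=\tfrac12\big((|D|\psi)^2-\psi_x^2\big).
$$

They cancel in the equations for $\tilde\eta,\tilde\psi$ by the identity $\mathcal H(f\mathcal Hg+g\mathcal Hf)=\mathcal Hf\,\mathcal Hg-fg$. Up to quartic terms, what remains is

$$
\begin{aligned}
\tilde\eta_t-|D|\tilde\psi&=G_2\psi+|D|(\alpha\mathcal Hn_1),\\
\tilde\psi_t+\tilde\eta&=|D|\psi\,(n_1+\eta_x\psi_x)+\mathcal H\big(\mathcal Hn_1\,|D|\psi+\alpha|D|n_2\big).
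\end{aligned}\tag{9}
$$

Expand to degree nine and invert the change of variable by iteration. No negative power of $|D|$ appears, because $\psi$ enters only through $\psi_x$ and $|D|\psi$. Every term has an outer factor $D$, $|D|$ or $\Lambda$, which gives (a). The symmetry $u(x,t)\mapsto\bar u(-x,-t)$ makes all symbols real.

In an unbalanced cubic interaction with three wave numbers in the band, the fourth is near $-1$, $3$ or $-3$. Then $|\Xi|$ is near $2$, $3-\sqrt3$ or $3+\sqrt3$. Dividing by $\Xi$, we remove these interactions with a cubic change of variable. It creates only terms of degree at least five. This gives (b).

For (c), first take $u=Ae^{ix}$ with $A$ real. Then $n_1=0$ and $n_2=-\frac12A^2\cos2x$. The right sides of (9) have first harmonics $\frac14A^3\sin x$ and $-\frac34A^3\cos x$. Hence $\mathcal T(1,1,1)=\frac12$.

The symbol can fail to be smooth only where a multiplier acts on a pair $u_{k_1}\bar u_{k_3}$, of wave number $p=k_1-k_3$. On this pair, $n_2$ vanishes, $|D|(\eta|D|\psi)$ has symbol $O(p^2)$, and $\eta\psi_x$ has symbol $(\sqrt{k_1}+\sqrt{k_3})/4$. To first order, the only nonsmooth quantity is therefore $\mathcal Hn_1=-\frac12|D||u|^2$. In (9) it contributes $-\frac12u|D||u|^2$ to $iz_t$. Symmetrizing in $k_1,k_2$ gives (c). ∎

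## B. The spectrum stays narrow

Let $z_{\rm in}=\Pi z$ and $z_{\rm out}=z-z_{\rm in}$. **The envelope is defined by $z_{\rm in}=\mathcal Pq$.** Its wave number $K$ is related to $k$ by $k=1-\varepsilon K$. Its linear frequency is

$$
\Omega(K)=2\varepsilon^{-2}\big(1-\sqrt{1-\varepsilon K}\big)^2=\tfrac12K^2+\tfrac14\varepsilon K^3+O(\varepsilon^2K^4),
$$

and $\Omega\ge K^2/4$ on the band. Put

$$
I=\|q\|_2^2,\qquad \mathcal E=\int\big(\bar q\,\Omega q-\tfrac12|q|^4\big)dX+8\varepsilon^{-3}\|z_{\rm out}\|_2^2 .
$$

To control high derivatives we use the quintic energy inequality of Deng, Ionescu and Pusateri [13, Theorem 1.1], in the case of the line. Let $\psi^\sharp=\psi-T_B\eta$ be the good unknown, where $T_B$ is the paraproduct with the vertical velocity. Put $A_N=\|\eta+i\Lambda\psi^\sharp\|_{H^N}$. Suppose that $\sigma(t)\ll1$ bounds $\sum_j(1+2^{4j})\|P_jf\|_\infty$ for $f=\eta,\Lambda\psi,\Lambda\psi^\sharp$, where $P_j$ are the Littlewood–Paley projections. Suppose also that $A_N+\|\Lambda\psi\|_{H^{N-1/2}}\le A$. Then

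$$
A_N(t)^2\lesssim A_N(0)^2+A^2\int_0^t\sigma^3dt.\tag{10}
$$

For small $\|u\|_{H^7}$, the standard paraproduct bounds give $\|u\|_{H^{N-1/2}}\lesssim A_N\lesssim\|u\|_{H^{N+1}}$ and allow $\sigma\lesssim\|\langle k\rangle^4\hat u\|_1+\|u\|_{H^7}^2$. Smooth solutions continue as long as $A_N$ stays small [14].

**Lemma 2.** *Let $Q_0$ lie in a bounded set of Schwartz functions, and let $u(0)$ be admissible. The solution exists for $t\le\varepsilon^{-3+\kappa}$, and*

$$
\|q\|_{H^1}+\varepsilon^{-3/2}\|z_{\rm out}\|_2\lesssim1,\qquad \|u-\mathcal Pq\|_2\lessapprox\varepsilon^{3/2},
$$

$$
|I(\tau)-I(0)|+|\mathcal E(\tau)-\mathcal E(0)|\lessapprox\varepsilon(1+\tau).\tag{11}
$$

The proof is an almost-conservation argument with bilinear estimates, in the manner of [15].

*Proof.* Admissibility gives $z(0)=\mathcal PQ_0+O(\varepsilon^2)$ in $L^2$. Thus

$$
\|z_{\rm out}(0)\|_2\lesssim\varepsilon^2,\qquad\|q(0)-Q_0\|_2\lesssim\varepsilon^{3/2},\qquad\|q(0)-Q_0\|_{H^1}\lesssim\varepsilon^{1/2}.\tag{12}
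$$

Put $m(k)=\varepsilon+\min(|k-1|,1)$. We argue by continuity, assuming

$$
A_N\le\varepsilon^{1/2-\delta},\qquad\|m\hat z\|_2\le\varepsilon^{3/2-\delta}.\tag{13}
$$

*Step 1: size of the terms.* For $N$ large, wave numbers above $\varepsilon^{-\delta}$ contribute $O(\varepsilon^{10})$ to every norm used below, and we discard them from $z$. All symbols are then $O^*(1)$, and the remainder in (8) is $O^*(\varepsilon^5)$. By (13), $\|\hat z\|_2\lessapprox\varepsilon^{1/2}$ and $\|\hat z\|_1\lessapprox\varepsilon$.

By Young's inequality an $n$-linear term is $O^*(\varepsilon^{n-1/2})$ in $L^2$. It is $O^*(\varepsilon^{n+1/2})$ if its symbol is $O^*(m(k_j))$ for some input, in particular if an input lies outside the band. It follows that $\|u-z\|_2\lessapprox\varepsilon^{3/2}$ and $\sigma\lessapprox\varepsilon$. By Lemma 1(c), it also follows that

$$
i\partial_tz_{\rm in}=\Lambda z_{\rm in}+\tfrac12\Pi(|z_{\rm in}|^2z_{\rm in})+g,\qquad\|g\|_2\lessapprox\varepsilon^{7/2}.\tag{14}
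$$

This proves the bound for $I$ in (11).

By Lemma 1(b), the two largest of the four values of $m$ in a cubic interaction are comparable. So the nonlinearity in (8), multiplied by $m$, is $O^*(\varepsilon^{7/2})$ in $L^2$. On a time interval $J$ of length at most $4\varepsilon^{-2}$, define

$$
F(k)=\sup_J|\hat z|+\int_J|\partial_t(e^{it\omega}\hat z)|\,dt.
$$

Then $\|mF\|_2\lessapprox\varepsilon^{3/2}$, $\|F\|_2\lessapprox\varepsilon^{1/2}$ and $\|F\|_1\lessapprox\varepsilon$. Integrating by parts in time, the integral over $J$ of any interaction is bounded by a constant times

$$
\int|\text{symbol}|\;\Gamma\prod F(k_j),\qquad\Gamma=\min(\varepsilon^{-2},|\Xi|^{-1}),\tag{15}
$$

where the product includes the output.

*Step 2: the energy identity.* Let $w(k)=\frac12(\sqrt k-1)^2$ in the band and $w=1$ outside it. Then

$$
\tfrac18\varepsilon^3\mathcal E=\int w|\hat z|^2dk-\tfrac14\int|z_{\rm in}|^4dx.
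$$

When $g=0$, the part involving $z_{\rm in}$ is a combination of the conserved mass, momentum and Hamiltonian of (14). Its time derivative is therefore $2\operatorname{Im}\langle g,\,w(D)z_{\rm in}-\frac12|z_{\rm in}|^2z_{\rm in}\rangle$. The derivative of $\|z_{\rm out}\|_2^2$ follows from (8). We claim that the sum of the two has integral $O^*(\varepsilon^4)$ over $J$.

Since $\|w\hat z\|_2\lessapprox\varepsilon^{3/2}$, Step 1 shows that the following contributions are $O^*(\varepsilon^6)$ at each time:

* the pairing of $g$ with $|z_{\rm in}|^2z_{\rm in}$;
* the remainder and all $\mathcal N_n$ with $n\ge5$;
* the terms of $\mathcal N_4$ with an input outside the band.

*Step 3: the other quartic terms.* With four inputs in the band, the output is near $0$, $\pm2$ or $\pm4$, hence outside the band. Near $\pm2$ and $\pm4$ we have $|\Xi|\gtrsim1$. Near zero we have $|k|^{1/2}\le|\Xi|+C\max_jm(k_j)$, with the maximum taken over the inputs. By Lemma 1(a), in all cases $|\text{symbol}|\,\Gamma\lessapprox\varepsilon^{-2}\max_jm(k_j)$. So (15) is

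$$
\lessapprox\varepsilon^{-2}\|mF\|_2^2\|F\|_1^3\lessapprox\varepsilon^4.
$$

*Step 4: the cubic terms.* Relabel the four wave numbers so that $m(k_1)\ge\dots\ge m(k_4)$. Restrict to dyadic regions $m(k_j)\approx L_j$, of which there are $O^*(1)$. We have $L_1\approx L_2=:L$. The symbol is $O^*(L^3)$: it equals $w(\mathcal T-\frac12)$ if all four wave numbers are in the band, and otherwise $L\approx1$. The restrictions $F_j$ of $F$ satisfy

$$
\|F_j\|_2\lessapprox\varepsilon^{3/2}L_j^{-1}\lesssim\varepsilon^{1/2},\qquad\|F_j\|_1\lessapprox\varepsilon^{3/2}L_j^{-1/2}.
$$

It suffices to show that $\int\Gamma\prod F_j\lessapprox\varepsilon^4L^{-3}$.

If $L_4\approx L$, this follows from $\Gamma\le\varepsilon^{-2}$ and Young's inequality.

Suppose $L_4\ll L$. By the Cauchy–Schwarz inequality the integral is at most $S_{13}S_{24}$, where $S_{ij}^2=\int\Gamma F_i^2F_j^2$ over the same region. The group velocity satisfies $|\omega'(k)-\frac12|\gtrsim\min(|k-1|,1)$, and it is Lipschitz on the band. For fixed $k_1,k_3$ we therefore have

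$$
|\partial\Xi/\partial k_4|=|\omega'(k_4)-\omega'(k_2)|\gtrsim L.
$$

The variable $k_4$ ranges over boundedly many intervals on which $\Xi$ is monotone. Hence $\int\Gamma\,dk_4\lessapprox L^{-1}$, and $S_{13}\lessapprox\varepsilon^3L^{-3/2}L_3^{-1}$. There are two cases.

* If $L_3\ll L$, the same argument applies to $S_{24}$. Both factors are $O^*(\varepsilon^2L^{-3/2})$.
* If $L_3\approx L$, we use $\int\Gamma\,dk_3\lessapprox\varepsilon^{-2}L$ to get $S_{24}\lessapprox\varepsilon L^{-1/2}$. In this case $S_{13}\lessapprox\varepsilon^3L^{-5/2}$.

In each case the product is $O^*(\varepsilon^4L^{-3})$.

*Step 5: closing the argument.* Summing over $O(1+\tau)$ intervals proves (11). Its right side is small for $t\le\varepsilon^{-3+\kappa}$. The Gagliardo–Nirenberg inequality then bounds $\|q\|_{H^1}$ and $\varepsilon^{-3/2}\|z_{\rm out}\|_2$ by a constant, so $\|m\hat z\|_2\lesssim\varepsilon^{3/2}$. Also $\int\sigma^3dt\lessapprox\varepsilon^\kappa$, so (10) gives $A_N\lesssim\varepsilon^{1/2}$. Both bounds improve (13). ∎

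## C. The perturbation of the NLSE

Define $P$ by $iq_\tau+\frac12q_{XX}+|q|^2q=P$. For a Schwartz function $Q$, put

$$
r_0=\|q-Q\|_2,\qquad r_1=\|q-Q\|_{H^1}+\varepsilon^{-3/2}\|z_{\rm out}\|_2 .
$$

**Lemma 3.** *There are real constants $c_1,c_2$ such that, with*

$$
\mathcal D(Q)=Q|D||Q|^2+i\big(\tfrac14Q_{XXX}+c_1|Q|^2Q_X+c_2Q^2\bar Q_X\big),
$$

*the difference $P'=P-\varepsilon\mathcal D(Q)$ satisfies*

$$
\|P'\|_{H^{-2}}\lessapprox\varepsilon(r_1+\varepsilon),\qquad\|P'\|_{H^{-3}}\lessapprox\varepsilon(r_0+r_1^2+\varepsilon).
$$

*The bounds are uniform for $Q$ in a bounded Schwartz set and its translates. Apart from the term $(\Omega-\frac12K^2)(q-\Pi Q)$, the first bound holds in $L^2$. Taking $Q=0$ gives $\|P\|_{H^{-2}}\lessapprox\varepsilon$.*

*Proof.* Passing from (8) to the envelope equation divides $L^2$ norms by $\varepsilon^{5/2}$. A quartic term with output in the band has an input outside it. So all terms of degree at least four contribute $O^*(\varepsilon^2)$.

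We may replace $Q$ by $\Pi Q$, with error $O(\varepsilon^{10})$. Write the whole rescaled field $z$ as $\Pi Q+Z$. Then

$$
\|Z\|_2\lesssim r_0+\varepsilon,\qquad\|\hat Z\|_1+\|(m/\varepsilon)\hat Z\|_2\lessapprox r_1+\varepsilon^{10}.
$$

The linear part of $P$ has symbol $O(\varepsilon|K|^3)$. Applied to $q-\Pi Q$, it obeys both bounds.

The cubic part of $P$, including the term $(1-\Pi)|q|^2q$, has symbol $O^*(\max_jm(k_j))$. By Young's inequality, its terms containing $Z$ are $O^*(\varepsilon r_1)$ in $L^2$. Those containing at least two factors $Z$ are $O^*(\varepsilon r_1^2)$. A term with exactly one $Z$ is balanced, by Lemma 1(b). Its symbol is then $O^*(\varepsilon\langle K\rangle\langle K'\rangle\langle K''\rangle)$, where $K$ is the output and $K',K''$ belong to the two factors $Q$. Such a term is $O^*(\varepsilon\|Z\|_2)$ in $H^{-1}$.

Finally, the terms containing only $Q$ equal $\varepsilon\mathcal D(Q)+O(\varepsilon^2)$, by Lemma 1(c) and the expansion of $\Omega$. ∎

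## D. Scattering data and proof of Theorem 1

Let $\Delta(\lambda)=\det(\Phi^-,\Phi^+)$. We use three classical facts [1,16,17].

1. The NLSE conserves $\Delta$ and multiplies $b_j$ by $e^{2i\lambda_j^2\tau}$.
2. Darboux transformations remove $n$ simple eigenvalues from $q$. They leave a potential $\tilde q$ with $\|\tilde q\|_2^2=\mathcal R:=I-4\sum\operatorname{Im}\lambda_j$.
3. Conversely, $q=\tilde q+\mathcal G(\Psi_1,\dots,\Psi_n)$, where $\Psi_j=\tilde\Phi^-(\lambda_j)-b_j\tilde\Phi^+(\lambda_j)$. For distinct $\lambda_j$, the dressing term $\mathcal G$ is a smooth function of the directions of the $\Psi_j$ in $\mathbb{CP}^1$.

Koch and Tataru [18] prove far more general estimates for this dressing map. We include the simple case that we need.

**Lemma 4.** *(a) Let $\lambda$ lie in a compact subset of the upper half-plane, and let $l=0,1,2$. The gradient of $\Delta$ with respect to $q$ maps $H^l$ to $H^{l+1}$, and it is bounded and Lipschitz on bounded sets. The same holds for $\lambda_j$ and $\log b_j$ in an $L^2$ neighborhood of a multi-soliton with distinct eigenvalues.*

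*(b) Suppose $q$ has $n$ simple eigenvalues near fixed distinct points, and $\mathcal R$ is small. The $n$-soliton $Q$ with the same $\lambda_j,b_j$ satisfies $\|q-Q\|_2\lesssim\mathcal R^{1/2}$, uniformly in the $b_j$.*

*Proof.* (a) Write $\Phi^\mp=e^{\mp i\lambda X}f^\mp$. Then

$$
f_2^-=-\int_{-\infty}^Xe^{2i\lambda(X-Y)}\bar qf_1^-\,dY,\qquad f_1^-=1+\int_{-\infty}^Xqf_2^-\,dY .
$$

Eliminating $f_2^-$ gives a Volterra equation. Its kernel is bounded by the integrable function $|q|\,(|q|*e^{-2\operatorname{Im}\lambda|\cdot|})$, so its solution is analytic in $q\in L^2$. For $q\in H^l$ the equations give $f_2^-\in H^{l+1}$, $f_1^-\in L^\infty$ and $\partial_Xf_1^-\in H^l$. The same holds for $f^+$ with the components exchanged. Differentiating the Wronskian gives

$$
\delta\Delta=\int\big(f_2^-f_2^+\,\delta q+f_1^-f_1^+\,\delta\bar q\big)\,dX.
$$

This proves the claim for $\Delta$, and hence for its simple zeros.

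The number $b_j$ is the ratio of $\Phi^-$ to $\Phi^+$ at any point $X_0$. The variations of $\Phi^\mp(X_0)$ are given by the same Wronskian formula on half-lines, with the other Jost solution replaced by solutions having Cauchy data at $X_0$. These satisfy the same Volterra estimates. So the gradient of $b_j$ has the stated regularity on each side of $X_0$. Since $X_0$ is arbitrary, it has this regularity on the line.

(b) By density we may take $q$ Schwartz. For the small potential $\tilde q$, the functions $\tilde f_2^-,\tilde f_1^+$ are $O(\mathcal R^{1/2})$ in $L^2\cap L^\infty$. The functions $\tilde f_1^-,\tilde f_2^+$ equal $1+O(\mathcal R)$. Let $\Psi_j^0=(e^{-i\lambda_jX},-b_je^{i\lambda_jX})$, which corresponds to $\tilde q=0$ and so produces $Q$. The angle between $\Psi_j$ and $\Psi_j^0$ is

$$
\lesssim\frac{|\det(\Psi_j,\Psi_j^0)|}{|\Psi_j^0|^2}\lesssim|\tilde f_2^-|+|\tilde f_1^+|+\mathcal R\operatorname{sech}a_j(X-x_j).
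$$

Its $L^2$ norm is $O(\mathcal R^{1/2})$. The claim follows because $\mathcal G$ is Lipschitz. ∎

*Proof of Theorem 1.* By Lemmas 3 and 4(a), $|\partial_\tau\Delta|\lesssim\|P\|_{H^{-2}}\lessapprox\varepsilon$. Rouché's theorem and (12) give simple zeros with

$$
|\lambda_j(\tau)-\lambda_j(Q_0)|\lessapprox\varepsilon(1+\tau).\tag{16}
$$

Together with (11), this gives $\mathcal R\lessapprox\varepsilon(1+\tau)\lesssim\varepsilon^\kappa$. Lemmas 4(b) and 2 finish the proof. ∎

## E. Proof of Theorem 2

Let $Q(\tau)$ be the two-soliton with the scattering data of $q$. While $|d|\le R$, it stays in a compact family modulo translation and phase. The variables $a_j,v_j,d,\varphi$ are invariant under these symmetries, so all constants below are uniform.

*Step 1: the equations for the scattering data.* The NLSE energy $E=\frac12\int(|q_X|^2-|q|^4)$ equals $\sum(a_jv_j^2-a_j^3/3)$ on multi-solitons. By (11), (12) and (16), $\mathcal E=E(Q)+O^*(\varepsilon(1+\tau))$. On the other hand, expanding $\mathcal E$ around $\Pi Q$ gives $\mathcal E\ge E(Q)+cr_1^2-C(r_0+\varepsilon)$ with $c>0$. Hence

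$$
r_1^2\lessapprox r_0+\varepsilon(1+\tau).
$$

Let $Y$ be one of $a_j,v_j,d,\varphi$, and let $dY$ be its differential. Put $\mathcal F_Y=dY(Q)[-i\mathcal D(Q)]$, a smooth function of these variables. By Lemma 4(a), $\nabla Y(Q)$ is bounded in $H^3$. The difference $\nabla Y(q)-\nabla Y(Q)$ is $O(r_0)$ in $H^1$ and $O(r_1)$ in $H^2$. We pair these with $P=\varepsilon\mathcal D(Q)+P'$ and use Lemma 3. The result is

$$
Y_\tau=Y_{\rm NLSE}+\varepsilon\mathcal F_Y+O^*\big(\varepsilon r_0+\varepsilon^2(1+\tau)\big).\tag{17}
$$

Here $Y_{\rm NLSE}$ is zero for $a_j$ and $v_j$. It is $v_1-v_2$ for $d$, and $\frac12(a_1^2-a_2^2)+\frac12(v_1-v_2)^2$ for $\varphi$.

Equation (17) also holds for $Y=I$. Indeed, the real multiplier $\Omega-\frac12K^2$ drops out of $\operatorname{Im}\langle P',q-\Pi Q\rangle$, and the rest of $P'$ is bounded in $L^2$.

The functional $\mathcal R=I-2(a_1+a_2)$ is nonnegative and vanishes on two-solitons. Its differential therefore vanishes there. So $\mathcal F_{\mathcal R}=0$, and (12) gives $\mathcal R(0)\lesssim\varepsilon^3$. By (17) and Lemma 4(b),

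$$
|\mathcal R_\tau|\lessapprox\varepsilon\mathcal R^{1/2}+\varepsilon^2(1+\tau).
$$

Integration gives $r_0\lesssim\mathcal R^{1/2}\lessapprox\varepsilon(1+\tau)$. This proves (iv), and the error in (17) is $O^*(\varepsilon^2(1+\tau))$.

*Step 2: phase averages at $v_1=v_2=0$.* The pairs $(\lambda_j,\log b_j)$ are canonical and commute with the remaining scattering data [16]. At zero velocities, the mass $2a_j$ and momentum $2a_jv_j$ thus generate the phase rotation and translation of the $j$th soliton alone. A Hamiltonian field $-i\,\delta H/\delta\bar q$ changes them at the rates $\partial_{\theta_j}H(Q)$ and $-\partial_{x_j}H(Q)$, respectively. In particular, its effect on $a_j$ has zero phase average.

The nonlocal term of $\mathcal D$ has Hamiltonian $\frac12[|q|^2]^2$, whose phase average is $V(d)$ plus a constant.

The local terms give the field $\frac14Q_{XXX}+c_1|Q|^2Q_X+c_2Q^2\bar Q_X$. That such terms are harmless at first order is familiar from Kodama's normal form [19]. Here we check it directly. The field commutes with complex conjugation, which sends $(a_j,v_j,d,\varphi)$ to $(a_j,-v_j,d,-\varphi)$. Its contribution to $\mathcal F_{v_j}$ is therefore odd in $\varphi$.

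For the amplitudes, note that $Q_{XXX}$ and $|Q|^2Q_X$ are Hamiltonian fields. The field $Q^2\bar Q_X$ has the same effect on $I$ and $E$ as $|Q|^2Q_X$. Both leave $I$ unchanged, and both change $E$ at the rate $\frac12\int(|Q|^2)_X|Q_X|^2dX$. Since $dI=2\sum da_j$, $dE=-\sum a_j^2da_j$ and $a_1\ne a_2$, the two fields have the same effect on each $a_j$.

The phase averages are therefore

$$
\langle\mathcal F_{a_j}\rangle=0,\qquad\langle\mathcal F_{v_1}\rangle=-\frac{V'(d)}{2a_1},\qquad\langle\mathcal F_{v_2}\rangle=\frac{V'(d)}{2a_2}.\tag{18}
$$

*Step 3: averaging.* Assume for now that $|v_j|\le C_0\sqrt\varepsilon$, with $C_0$ large. Let $\mathcal F^0_Y(d,\varphi)$ be $\mathcal F_Y$ at the initial amplitudes and zero velocities. By (16),

$$
\mathcal F_Y=\mathcal F_Y^0+O^*(\varepsilon^{1/2}(1+s)),\qquad\varphi_\tau=2\pi/T+O^*(\varepsilon^{1/2}(1+s)).
$$

Integrating (17) over one period and using (18) proves (iii), because $s\le\varepsilon^{-1/4+\kappa}$.

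Choose periodic functions $S_j(d,\varphi)$ with $(2\pi/T)\partial_\varphi S_j=\mathcal F^0_{v_j}-\langle\mathcal F^0_{v_j}\rangle$. Put $W_j=(v_j-\varepsilon S_j)/\sqrt\varepsilon$. Then (17) becomes

$$
\frac{dW_j}{ds}=\frac{(-1)^jV'(d)}{2a_j}+O^*(\varepsilon^{1/2}(1+s)),\qquad d_s=W_1-W_2+O(\varepsilon^{1/2}),
$$

with $a_j$ frozen at their initial values. So $a_1W_1+a_2W_2$ and $\frac12\mu(W_1-W_2)^2+V(d)$ change by

$$
O^*(\varepsilon^{1/2}(1+s)^2)=O^*(\varepsilon^{2\kappa}).
$$

This keeps the $W_j$ bounded independently of $C_0$, which justifies the assumption on $v_j$. It also proves (i). Gronwall's inequality gives (ii). ∎

## F. The binding potential

Since $\log(2\cosh\Theta-2\cos\varphi)=\Theta-2\sum_{n\ge1}n^{-1}e^{-n\Theta}\cos n\varphi$, equation (4) can be written as

$$
V=\tfrac12[\Theta_{XX}]^2+\sum_{n\ge1}n^{-2}\big[(e^{-n\Theta})_{XX}\big]^2-\tfrac12c_*(a_1^4+a_2^4),\qquad c_*=\frac{24\zeta(3)}{\pi^3}.\tag{19}
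$$

Let $\rho_1=\operatorname{sech}^2X$. The Fourier transforms of $\rho_1$ and $\operatorname{sech}X$ are $\pi K/\sinh(\pi K/2)$ and $\pi\operatorname{sech}(\pi K/2)$. They give

$$
[a^2\rho_1(a\,\cdot)]^2=c_*a^4,\qquad[\rho_1']^2=\frac{480\zeta(5)}{\pi^5},\qquad[\operatorname{sech}'']^2=\frac{450\zeta(5)}{\pi^5}.\tag{20}
$$

As $|d|\to\infty$, the intensity (3) is the sum of two single-soliton intensities, up to an error exponentially small in $H^1$. They have masses $2a_1$ and $2a_2$ and lie at distance $|d|+O(1)$. Their self-energies cancel the constant in (4). Away from the diagonal, $|D|$ has kernel $-1/(\pi(X-Y)^2)$, so their cross term gives (6).

For (7), scale to $a_1=1$ and $a_2=\gamma$. Put $x_1=0$ and $y=\gamma d$. Then

$$
2\gamma\cosh\Theta=\cosh X\cosh(\gamma X+y)\,\big(1+\gamma^2-2\gamma\tanh X\tanh(\gamma X+y)\big).
$$

Use $\Theta=\log(2\cosh\Theta)-(2\cosh\Theta)^{-2}+\dots$ and expand in $\gamma$. Uniformly in $y$, with errors measured in $H^1$,

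$$
\begin{aligned}
(e^{-\Theta})_{XX}&=\gamma\operatorname{sech}y\;\operatorname{sech}''X+O(\gamma^2),\\
\Theta_{XX}&=\rho_1(X-2\gamma\tanh y)+\gamma^2\rho_1(\gamma X+y)
-\gamma^2\operatorname{sech}^2y\,\big(2(X\tanh X)''+\rho_1''\big)+O(\gamma^{5/2}).
\end{aligned}
$$

The terms $n\ge2$ in (19) are $O(\gamma^4)$. The slowly varying term $\gamma^2\rho_1(\gamma X+y)$ contributes $O(\gamma^{5/2})$, because $|D|$ applied to it has that size in $L^2$.

Finally, $(X\tanh X)''$ is the derivative of $a^2\rho_1(aX)$ with respect to $a$ at $a=1$. By (20), $\int\rho_1|D|(X\tanh X)''dX=2c_*$. Therefore

$$
V=\gamma^2\operatorname{sech}^2y\,\big(-4c_*+[\rho_1']^2+[\operatorname{sech}'']^2\big)+O(\gamma^{5/2}),
$$

which is (7).
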